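\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools,fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pv}{p.v.}

\begin{document}

\title[Infinite density and small Riesz transforms]{A measure of infinite density with a small Riesz transform \\ is lower dimensional}
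\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 28A75, 28A78, 31B25.}
\keywords{Riesz transform, singular measure, Poisson integral, rectifiability.}

\begin{abstract}
We study how slowly the $s$-dimensional Riesz transform of a finite measure on $\R^n$ can grow at points of infinite upper $s$-density. We prove that at almost every such point either the transform is, along a sequence of scales, at least a fixed multiple of the Poisson integral, or the local dimension of the measure is close to an integer $k<s$. For $s=n$ this extends a theorem of Jones and Poltoratski from the line to all dimensions. We then show that if the maximal Riesz transform of a positive measure is finite, then its part of infinite density is a sum of rectifiable measures of integer dimensions $k<s$. This was known for the Cauchy transform in the plane, by work of Tolsa. As a consequence, no upper density assumption is needed to deduce rectifiability from the existence of principal values.
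\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The relative growth of the Poisson and conjugate Poisson integrals at typical points of a singular measure was studied by Jones and Poltoratski \cite{JP}. Both integrals have versions of every order $s\in(0,n]$ in $\R^n$. For a finite complex Borel measure $\sigma$, $x\in\R^n$ and $t>0$, we let
\[
R\sigma(x,t)\coloneqq\int\frac{x-y}{(|x-y|^2+t^2)^{(s+1)/2}}\,d\sigma(y),\qquad
P\sigma(x,t)\coloneqq\int\frac{t}{(|x-y|^2+t^2)^{(s+1)/2}}\,d\sigma(y).
\]
The truncated Riesz transforms of $\sigma$, and the upper density of a positive measure $\mu$, are
\[
R_r\sigma(x)\coloneqq\int_{|x-y|>r}\frac{x-y}{|x-y|^{s+1}}\,d\sigma(y),\qquad
\Theta^{*}(\mu,x)\coloneqq\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s},
\]
and we put $R_*\sigma\coloneqq\sup_{r>0}|R_r\sigma|$. The result of \cite{JP} concerns $n=s=1$. It says that the singular part of $\sigma$ is discrete on any set where $R\sigma(x,t)=o(P\sigma(x,t))$ as $t\to0$. That paper also discusses related questions for Riesz transforms in $\R^n$. There the answer cannot be the same, because the Riesz transform of surface measure on a flat disc of any dimension is bounded at each interior point of the disc. We formulate the problem as follows.

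\begin{question}\label{Q1}
What can be said about a singular measure on $\R^n$ whose Riesz transform is small compared with its Poisson integral?
\end{question}

A closely related line of work connects Riesz transforms with rectifiability. A measure is \emph{$k$-rectifiable} if it is absolutely continuous with respect to $\HH^k$ and is carried by countably many Lipschitz images of $\R^k$. For $k=0$ this means that it is discrete. Mattila and Preiss \cite{MP} deduced rectifiability from the existence of the principal values $\lim_{r\to0}R_r\mu(x)$ when the lower density is positive and finite. Tolsa \cite{To08} and Ruiz de Villa and Tolsa \cite{RT} treated the case $0<\Theta^*(\mu,x)<\infty$. For $L^2$ bounds in place of principal values, see \cite{NTV} for sets of finite measure in codimension one, and the recent preprint \cite{OAI} for Ahlfors regular measures in higher codimension. Each of these results assumes that a density is finite.

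For the Cauchy transform, that is, for $n=2$ and $s=1$, Tolsa \cite{To07} removed this assumption. He proved that if $R_*\mu<\infty$ almost everywhere, then $\mu$ is the sum of a discrete measure, a $1$-rectifiable measure and a measure of zero density. His proof uses Menger curvature, a method which is not available for the higher dimensional kernels \cite{Fa}.

\begin{question}\label{Q2}
What is the structure of $\mu$ on the set where $R_*\mu<\infty$ and $\Theta^*(\mu,\cdot)=\infty$?
\end{question}

\noindent To our knowledge, Question~\ref{Q1} has been open for $n\ge2$, and Question~\ref{Q2} for $s>1$. We answer both, for all $n$ and $s$. The main result is the following.

\begin{theorem}\label{main}
Given $n\in\N$, $s\in(0,n]$ and $\delta\in(0,\frac12)$, there is $\varepsilon=\varepsilon(n,s,\delta)>0$ with the following property. Let $\sigma$ be a finite complex Borel measure on $\R^n$ and let $\mu=|\sigma|$. For $\mu$-almost every $x$ such that
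\begin{equation}\label{hyp}
\Theta^*(\mu,x)=\infty\qquad\text{and}\qquad\sup_{t>0}\big(|R\sigma(x,t)|-\varepsilon P\mu(x,t)\big)<\infty,
\end{equation}
there is an integer $k\in[0,s)$ with
\[
k-\delta\le\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le k+\delta,
\]
and $x$ is an atom if $k=0$. At $\mu$-almost every point where \eqref{hyp} holds for all $\varepsilon>0$, both limits equal $k$, and every tangent measure of $\mu$ is a multiple of $\HH^k$ on a $k$-plane.
\end{theorem}

\noindent Take $s=n$ and let $\sigma$ be singular, so that $\Theta^*(\mu,\cdot)=\infty$ holds $\mu$-almost everywhere. Theorem~\ref{main} shows that the part of $\sigma$ where $R\sigma=o(P\mu)$ is carried by a set of Hausdorff dimension at most $n-1$. Flat discs show that each of the dimensions $0,\dots,n-1$ occurs. Moreover,
\[
\limsup_{t\to0}\frac{|R\sigma(x,t)|}{P\mu(x,t)}\ge\varepsilon(n,n,\delta)
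\]
at $\mu$-almost every point where the upper local dimension exceeds $n-1+\delta$. On the line this holds at almost every point which is not an atom, so we recover the theorem of \cite{JP} with a lower bound that does not depend on the measure. Our proof uses compactness and gives no explicit value of $\varepsilon$.

The answer to Question~\ref{Q2} is a consequence of Theorem~\ref{main}.

\begin{theorem}\label{rect}
Let $\mu$ be a finite positive Borel measure on $\R^n$ and let $s\in(0,n]$. The restriction of $\mu$ to $\{x;\ R_*\mu(x)<\infty,\ \Theta^*(\mu,x)=\infty\}$ is a sum $\sum_{0\le k<s}\mu_k$, where $\mu_k$ is $k$-rectifiable.
\end{theorem}

Our starting point is the work of Gonz\'alez-Riquelme and Kosz \cite{GK} on the maximal function of the distribution function $f$ of an Ahlfors regular measure $\mu$ on the line. They observe that a gap in the support unbalances the centered averages of $f$ next to it. The set where no centered average exceeds $f$ therefore misses a fixed proportion of the mass of every interval, and so it is $\mu$-null. This is relevant here because, for $n=s=1$, the function $-R\mu/\pi$ is the $t$-derivative of the Poisson averages of $f$. Lahti and Weigt \cite{LW} recast the argument in terms of blow-ups and density points. They also pointed out the obstacle to going further: some singular measures have only flat blow-ups, and so have no gaps at all.

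We follow the same strategy, and show that the set where Theorem~\ref{main} fails cannot carry almost all the mass of a ball of high density. In higher dimensions a gap need not unbalance the measure, but if it does not, then it lowers the dimension, and this can happen only finitely many times. When there are no gaps, we replace them by the balls on which the density or the approximating plane has changed by a fixed amount.

Several other known ideas enter the proof. Blow-ups of blow-ups, and the connectedness argument of Lemma~\ref{persist}, go back to Preiss \cite{Pr}. Our balanced measures are a variant of the symmetric measures of \cite{Ma95,MP}. The use of a Taylor expansion and a trace in Lemma~\ref{basic} is modeled on \cite{To08,RT}. The stopping time graph of Section~\ref{S5} follows David and Semmes \cite{DS} and L\'eger \cite{Le}, and combining it with a lower $L^2$ bound for the Riesz transform is an idea of Tolsa \cite{To08}.

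In Section~\ref{S2} we collect the basic tools and reduce Theorem~\ref{main} to a statement about blow-ups. Section~\ref{S3} illustrates the role of gaps for the Cantor measure. In Section~\ref{S4} we carry out the reduction of dimension, which completes the proof when $s$ is not an integer. The remaining case is settled in Section~\ref{S5}. In Section~\ref{S6} we prove Theorem~\ref{rect} and apply it to principal values.

\section{Preliminaries and main reduction}\label{S2}

Write $K(z,t)\coloneqq z(|z|^2+t^2)^{-(s+1)/2}$. Its derivatives of order $i$ in $(z,t)$ are $O((|z|+t)^{-s-i})$. We have $K(z,t)=K(z,0)\Psi(|z|/t)$, where $\Psi(u)=(u^2/(1+u^2))^{(s+1)/2}$ increases from $0$ to $1$. Hence
\begin{equation}\label{avg}
|R\sigma(x,t)|=\Big|\int_0^\infty R_{ut}\sigma(x)\Psi'(u)\,du\Big|\le R_*\sigma(x).
\end{equation}
For a finite positive measure $\mu$ we have $c\,t^{-s}\mu(B(x,t))\le P\mu(x,t)\le C\sup_r r^{-s}\mu(B(x,r))$. Thus $\Theta^*(\mu,x)=\infty$ if and only if $P\mu(x,\cdot)$ is unbounded.

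Let $w(y)\coloneqq(1+|y|^2)^{-(s+1)/2}$, and let $\MM$ be the set of nonzero positive Radon measures $\nu$ with $\int w\,d\nu<\infty$. We write $\nu_j\to\nu$ if $\int f\,d\nu_j\to\int f\,d\nu$ for all continuous $f=O(w)$. This is weak convergence of the finite measures $w\nu_j$, so it comes from a metric, which we fix. Define
\[
\nu^{x,t}(E)\coloneqq t^{-s}\nu(x+tE),\qquad \nu_{x,t}\coloneqq\frac{\nu^{x,t}}{P\nu(x,t)},\qquad
\widetilde R\nu(z,\tau)\coloneqq\int\big(K(z-y,\tau)-K(-y,1)\big)\,d\nu(y).
\]
Then $P\nu^{x,t}(z,\tau)=P\nu(x+tz,t\tau)$, and $R$ scales in the same way. We also put
\[
H_\nu(x,t)\coloneqq\frac{t\,\nabla_x\widetilde R\nu(x,t)}{P\nu(x,t)},\qquad
a(\nu)\coloneqq\partial_\tau\log P\nu(0,\tau)\big|_{\tau=1},
\]
so that $t\,\partial_t\log P\nu(x,t)=a(\nu_{x,t})$. All the kernels involved are $O(w)$, locally uniformly in the parameters. Therefore these objects depend continuously on $\nu\in\MM$ and the parameters jointly. Finally, let
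\[
Z(\nu)\coloneqq\{z\in\R^n;\ \widetilde R\nu(z,\tau)=0\text{ for all }\tau>0\}.
\]
We call $\nu$ \emph{balanced} if $\{0\}\cup\supp\nu\subset Z(\nu)$.

For an integer $k\in[0,s]$, a \emph{$k$-flat} measure is a positive multiple of $\HH^k|_V$, where $V$ is a $k$-dimensional linear subspace. The $k$-flat measures with $P\nu(0,1)=1$ form a compact set $\FF_k\subset\MM$. Its elements satisfy $\nu_{0,\tau}=\nu$ and $a(\nu)=k-s$.

\begin{lemma}\label{basic}
The following statements hold for measures in $\MM$.
\begin{enumerate}[label=(\alph*)]
\item\label{tight} If $P\nu_j(0,1)=1$ and $\limsup_jP\nu_j(0,L)\le L^{1/2}$ for each $L\ge1$, then a subsequence of $(\nu_j)$ converges in $\MM$.
\item\label{trace} For every linear subspace $V$ we have $a(\nu_{x,t})\ge\dim V-s-n\,\|H_\nu(x,t)|_V\|$.
\item\label{taylor} If $|x'-x|\le t$, then
\[
|H_\nu(x,t)(x'-x)|\le t\,\frac{|\widetilde R\nu(x',t)-\widetilde R\nu(x,t)|}{P\nu(x,t)}+C\,\frac{|x'-x|^2}{t}.
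\]
\item\label{flat} If $\nu$ is $k$-flat with support $V$, and $\Pi$ is the orthogonal projection onto $V^\perp$, then $\widetilde R\nu(z,\tau)=\tau^{-1}P\nu(z,\tau)\,\Pi z$. In particular, $Z(\nu)=V$ and $H_\nu(0,1)=\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\int_{|y|\ge L}w\,d\nu\le CL^{-1}P\nu(0,L)$, part \ref{tight} follows from Prokhorov's theorem. Differentiation gives
\[
H_\nu(x,t)=I-\frac{s+1}{P\nu(x,t)}\int\frac{t\,(x-y)\otimes(x-y)}{(|x-y|^2+t^2)^{(s+3)/2}}\,d\nu(y),\qquad a(\nu_{x,t})=n-s-\tr H_\nu(x,t).
\]
So $H_\nu$ is symmetric and $H_\nu\le I$. Splitting the trace between $V$ and $V^\perp$ gives \ref{trace}. Part \ref{taylor} is Taylor's formula, since $|\nabla_x^2\widetilde R\nu(\cdot,t)|\le Ct^{-2}P\nu(x,t)$ on $B(x,t)$.

In \ref{flat}, the formula for the $V^\perp$ component is immediate. The $V$ component vanishes at $(0,1)$. Its derivatives along $V$ vanish by translation invariance, and its other derivatives are absolutely convergent integrals of odd functions. Hence it is zero.
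\end{proof}

We will also use two classical facts about Lipschitz graphs. For the first see \cite{CDM,Da}. The second follows from the first and \cite[Theorem~2.21]{To14}.

\begin{lemma}\label{CZ}
Let $s=m$ be an integer and let $f\colon\R^m\to\R^{n-m}$ be $2$-Lipschitz.
\begin{enumerate}[label=(\alph*)]
\item\label{L2} If $G\in C^\infty(\R^n\setminus\{0\})$ is odd and homogeneous of degree $-m$, then the singular integral with kernel $G(p-q,f(p)-f(q))$ is bounded on $L^2(\R^m)$. Its norm is controlled by $n$ and by bounds for finitely many derivatives of $G$ on the unit sphere.
\item\label{weak} For every finite complex measure $\xi$ on $\R^n$ and $\alpha>0$, the set $\{p\in\R^m;\ R_*\xi(p,f(p))>\alpha\}$ has Lebesgue measure at most $C\alpha^{-1}|\xi|(\R^n)$.
\end{enumerate}
\end{lemma}

Theorem~\ref{main} reduces to the following statement.

\begin{proposition}\label{reduction}
For every $\gamma>0$ there is $\varepsilon=\varepsilon(n,s,\gamma)>0$ with the following property. If $\sigma$ is a finite complex measure and $\mu=|\sigma|$, then $\mu$-almost every $x$ satisfying \eqref{hyp} also satisfies
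\begin{equation}\label{goal}
\limsup_{t\to0}\dist(\mu_{x,t},\FF_k)\le\gamma\quad\text{for some integer }k\in[0,s).
\end{equation}
\end{proposition}

\begin{proof}[Proposition~\ref{reduction} implies Theorem~\ref{main}]
By compactness of $\FF_k$, there are $\gamma,c>0$ such that $\dist(\nu,\FF_k)\le2\gamma$ implies $|a(\nu)-(k-s)|\le\delta$ and $\nu(B(0,1))\ge c$. If \eqref{goal} holds, then for small $t$ the measure $\mu(B(x,t))$ is comparable to $t^sP\mu(x,t)$, and $t\,\partial_t\log P\mu(x,t)$ is within $\delta$ of $k-s$. Integration gives the bounds for the local dimension.

For $k=0$ we may also require that $\nu(\{\frac12\le|y|\le2\})<\nu(B(0,\frac12))$ in this neighborhood. Then $x$ belongs to one of the sets
\[
E_i\coloneqq\big\{x;\ \mu(\{y;\ \tfrac r2\le|y-x|\le2r\})<\mu(B(x,\tfrac r2))\text{ for all }r<1/i\big\}.
\]
If two points of $E_i$ were at distance $r\in(0,1/i)$, then each of the balls of radius $r/2$ around them would have less mass than the other. So $E_i$ is countable, and $\mu$-almost all of its points are atoms.

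If \eqref{hyp} holds for all $\varepsilon$, we let $\gamma\to0$ along a sequence. For almost every such $x$ we obtain
\begin{equation}\label{limit}
\lim_{t\to0}\dist(\mu_{x,t},\FF_k)=0\quad\text{for some integer }k\in[0,s),
\end{equation}
and this gives the last assertion.
\end{proof}

\section{Toy model: ternary Cantor measure}\label{S3}

For the ternary Cantor measure $\mu$, the gap argument of \cite{GK} transfers directly. This example is not used later.

\begin{example}
Let $n=s=1$. There is $c>0$ such that $\limsup_{t\to0}|R\mu(x,t)|/P\mu(x,t)\ge c$ for $\mu$-almost every $x$.
\end{example}

Let $I=[\alpha,\beta]$ be an interval of the construction, and put $\theta=\mu(I)/|I|$ and $t=\tau|I|$. There are gaps of length at least $|I|$ on both sides of $I$. Hence the mass outside $I$ contributes at most $|I|\int_{\R\setminus I}\dist(y,I)^{-2}d\mu(y)\le C\theta$ in absolute value to $R\mu(\beta,t)-R\mu(\alpha,t)$. By self-similarity and symmetry, the mass in $I$ contributes
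\[
2\theta\int\frac{y}{y^2+\tau^2}\,d\mu(y),
\]
and this integral tends to infinity as $\tau\to0$. So for a suitable fixed $\tau$ we have $|R\mu(\cdot,t)|\ge2\theta$ at an endpoint of $I$.

On $I$ we also have $t|\partial_xR\mu|\le P\mu\le C\theta$. Thus there are $N\in\N$ and $c>0$, independent of $I$, such that $|R\mu(\cdot,t)|\ge cP\mu(\cdot,t)$ on the descendant of $I$, $N$ generations later, which contains that endpoint. For each $t_0>0$, the set where $|R\mu(x,t)|<cP\mu(x,t)$ for all $t<t_0$ therefore misses the proportion $2^{-N}$ of the mass of every small $I$. It follows that this set is $\mu$-null.

\section{Theorem~\ref{main} for non-integer $s$}\label{S4}

In this section and the next one, $s\in(0,n]$ is arbitrary and we assume that Proposition~\ref{reduction} fails for some $\gamma=\gamma_0$. Thus for each $j\in\N$ there is a measure $\sigma_j=g_j\mu_j$, $|g_j|=1$, and a Borel set of positive $\mu_j$-measure on which \eqref{hyp} holds with $\varepsilon=1/j$ and \eqref{goal} fails. We write $P_j=P\mu_j$.

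We first make the data uniform. The kernel of $P$ is a superposition of indicator functions of balls. So if a finite positive measure $\xi$ satisfies $\xi(B(x,r))\le\mu_j(B(x,r))/j$ for small $r$, then $P\xi(x,\cdot)-P_j(x,\cdot)/j$ is bounded above. Combine this with the Lebesgue--Besicovitch differentiation theorem and inner regularity. Inside the Borel set above we find, one after another, compact sets $F_j^0\supset F_j^1\supset\dots\supset F_j^j$ of positive measure such that, for all $t>0$,
\begin{align}
|R\sigma_j(x,t)|+P\big(|g_j-g_j(x)|\mu_j\big)(x,t)&\le\tfrac2jP_j(x,t)+C_j,&&x\in F_j^0,\label{A}\\
P\big(\mu_j|_{\R^n\setminus F_j^{i-1}}\big)(x,t)&\le\tfrac1jP_j(x,t)+C_j,&&x\in F_j^i,\ 1\le i\le j.\label{B}
\end{align}
After multiplying $\sigma_j$ by a small positive number, we may assume that $C_j=1$.

From now on, sequences are indexed by infinite subsets of $\N$. A sequence $(x_j,t_j)$ is \emph{admissible} if $P_j(x_j,t_j)\to\infty$ and $x_j\in F_j^{i_j}$ for some $i_j\to\infty$. If $(\mu_j)_{x_j,t_j}\to\nu$ in $\MM$, we call $\nu$ its \emph{limit}. Let $\BB$ be the set of limits of admissible sequences. By a diagonal argument, $\BB$ is closed.

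\begin{lemma}\label{blow}
Let $(x_j,t_j)$ be admissible with limit $\nu$.
\begin{enumerate}[label=(\alph*)]
\item\label{inZ} If $x_j'\in F_j^0$ and $(x_j'-x_j)/t_j\to z$, then $z\in Z(\nu)$.
\item\label{inv} The measure $\nu$ is balanced, and $\nu_{z,\tau}\in\BB$ for all $z\in\supp\nu$ and $\tau>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda_j=P_j(x_j,t_j)$ and fix $\tau>0$. Let $x_j'\in\R^n$ be any points with $(x_j'-x_j)/t_j\to z$. Then $P_j(x_j',\tau t_j)/\Lambda_j\to P\nu(z,\tau)$. The function $K(x_j'-y,\tau t_j)-K(x_j-y,t_j)$ is bounded by a fixed multiple of the kernel of $P$ at $(x_j,t_j)$. By \eqref{A}, its integrals against $\sigma_j$ and against $g_j(x_j)\mu_j$ differ by $o(\Lambda_j)$. Hence
\begin{equation}\label{diff}
\Lambda_j^{-1}\,|R\sigma_j(x_j',\tau t_j)-R\sigma_j(x_j,t_j)|\to|\widetilde R\nu(z,\tau)|.
\end{equation}
If $x_j'\in F_j^0$, then the left side tends to $0$ by \eqref{A}. This proves \ref{inZ}, and the choice $x_j'=x_j$ gives $0\in Z(\nu)$.

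By \eqref{B}, the complement of $F_j^{i_j-1}$ contributes nothing to $\nu$. So every $z\in\supp\nu$ is the limit of $(x_j'-x_j)/t_j$ for some $x_j'\in F_j^{i_j-1}$. Then $z\in Z(\nu)$, and $(x_j',\tau t_j)$ is admissible with limit $\nu_{z,\tau}$.
\end{proof}

Let $V(\nu)$ denote the linear span of $\supp\nu$.

\begin{lemma}\label{growth}
If $\nu$ is balanced, then $\liminf_{\tau\to\infty}a(\nu_{0,\tau})\ge\dim V(\nu)-s$. Moreover, $\dim V(\nu)\le s$ for some $\nu\in\BB$.
\end{lemma}

\begin{proof}
For $z\in\supp\nu$ and $\tau\ge|z|$, Lemma~\ref{basic}\ref{taylor} gives $|H_\nu(0,\tau)z|\le C|z|^2/\tau$. So $H_\nu(0,\tau)|_{V(\nu)}\to0$, and Lemma~\ref{basic}\ref{trace} gives the first claim.

Now take $x_j\in F_j^j$. The function $P_j(x_j,\cdot)$ is continuous, unbounded, and tends to $0$ at infinity. Let $t_j$ be the largest point at which it equals $j$. By Lemma~\ref{basic}\ref{tight}, a subsequence of $(x_j,t_j)$ has a limit $\nu$, and $P\nu(0,\tau)\le1$ for $\tau\ge1$. By the first claim this forces $\dim V(\nu)\le s$.
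\end{proof}

We now fix
\[
k\coloneqq\min\{\dim V(\nu);\ \nu\in\BB\}\le s.
\]
The next lemma says that a limit of minimal dimension has no gaps.

\begin{lemma}\label{nogap}
If $\nu\in\BB$ and $\dim V(\nu)=k$, then $\nu\in\FF_k$.
\end{lemma}

\begin{proof}
We may assume that $k\ge1$. Let $V=V(\nu)$, and let $u$ be the restriction to $V$ of the real analytic function $P\nu(\cdot,1)=w*\nu$. Since $\nabla_zP\nu=\partial_\tau\widetilde R\nu$ and $\nu$ is balanced, $\nabla u$ vanishes on $\supp\nu$.

Suppose that $u$ is not constant. By analyticity, $\supp\nu$ is then covered by the countably many hypersurfaces $\{\partial^\alpha u=0,\ \nabla\partial^\alpha u\ne0\}$ of $V$, $|\alpha|\ge1$. One of them, $S$, has positive measure. Choose a $\nu$-density point $z\in S\cap\supp\nu$ of $S$ with $\liminf_{\tau\to0}\tau^{-k}\nu(B(z,\tau))>0$. The last condition holds almost everywhere for any Radon measure on $V$. Since $k\le s$, it implies that $\tau^{-1/2}P\nu(z,\tau)\to\infty$ as $\tau\to0$.

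For large $i$, let $\tau_i$ be the largest $\tau\le1$ at which this quantity equals $i$. Then $\tau_i\to0$, and $P\nu_{z,\tau_i}(0,L)\le L^{1/2}$ for $1\le L\le1/\tau_i$. By Lemmas~\ref{basic}\ref{tight} and~\ref{blow}\ref{inv}, a subsequence of $\nu_{z,\tau_i}$ converges to an element of $\BB$. As $z$ is a density point, this element is supported in the tangent space of $S$ at $z$. That space has dimension $k-1$, which contradicts the definition of $k$.

Thus $u$ is constant. In particular, $\nu$ is uniformly bounded on unit balls. Since $k<s+1$, we have $w\in L^1(V)$, and $w*(\nu-c\HH^k|_V)=0$ on $V$ for some $c>0$. The Fourier transform of $w|_V$ is positive, because $w$ is a mixture of Gaussians. For each $f\in C_c(V)$, Wiener's Tauberian theorem shows that the bounded function $f*(\nu-c\HH^k|_V)$ is zero. So $\nu=c\HH^k|_V$.
\end{proof}

Next we show that flatness persists for as long as the density stays large.

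\begin{lemma}\label{persist}
Let $(x_j,t_j)$ be admissible with a limit in $\FF_k$. Let $t_j'\in(0,t_j]$ satisfy $\min_{[t_j',t_j]}P_j(x_j,\cdot)\to\infty$. Then
\[
\max_{t\in[t_j',t_j]}\dist\big((\mu_j)_{x_j,t},\FF_k\big)\to0.
\]
\end{lemma}

\begin{proof}
Otherwise the maximum exceeds some $\gamma>0$ along a subsequence. Decreasing $\gamma$, we may assume that $a(\nu)\le k-s+\frac12$ whenever $\dist(\nu,\FF_k)\le\gamma$. Let $r_j$ be the largest $t\in[t_j',t_j]$ at which the distance equals $\gamma$. The elements of $\FF_k$ are invariant under dilations, so $t_j/r_j\to\infty$.

On $[r_j,t_j]$ we have $t\,\partial_t\log P_j(x_j,t)\le k-s+\frac12\le\frac12$. By Lemma~\ref{basic}\ref{tight}, a subsequence of the admissible sequence $(x_j,r_j)$ has a limit $\nu\in\BB$. It satisfies $\dist(\nu,\FF_k)=\gamma$, and $a(\nu_{0,\tau})\le k-s+\frac12$ for all $\tau\ge1$. Lemma~\ref{growth} gives $\dim V(\nu)\le k+\frac12$, so $\dim V(\nu)=k$. Then $\nu\in\FF_k$ by Lemma~\ref{nogap}, a contradiction.
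\end{proof}

\begin{proposition}\label{kequalss}
We have $k=s$.
\end{proposition}

\begin{proof}
Suppose that $k<s$. Choose $\gamma\in(0,\gamma_0)$ such that $a(\nu)<0$ whenever $\dist(\nu,\FF_k)\le\gamma$. By Lemma~\ref{nogap}, some admissible sequence $(x_j,t_j)$ has a limit in $\FF_k$. Since \eqref{goal} fails at $x_j$, for large $j$ there is a largest $t_j'<t_j$ with $\dist((\mu_j)_{x_j,t_j'},\FF_k)=\gamma$. The function $P_j(x_j,\cdot)$ is decreasing on $[t_j',t_j]$, so its minimum there is $P_j(x_j,t_j)$, which tends to infinity. This contradicts Lemma~\ref{persist}.
\end{proof}

\noindent If $s$ is not an integer, this is already a contradiction, and Theorem~\ref{main} is proved in that case.

\section{Proof of Theorem~\ref{main}}\label{S5}

It remains to rule out the case $k=s$. We call this integer $m$. Fix an admissible sequence $(x_j,t_j)$ with a limit in $\FF_m$. After a rotation, the limit is supported on $\R^m=\R^m\times\{0\}$. We write $y=(\pi y,y^\perp)\in\R^m\times\R^{n-m}$. If $m=n$, all normal components below are absent. Let $\lambda$ be Lebesgue measure on $\R^m$, let $P_0=P\lambda(0,1)$, and let $B_r=\R^m\cap B(0,r)$.

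We will approximate $\mu_j$ by a measure with density $\rho$ on the graph of a function $h$, where $\rho-1$ and $\nabla h$ are at most of a small size $\eta$. Infinite density forces them to be of size $\eta$ on average (Lemma~\ref{lower}). Smallness of the Riesz transform forces them to be of size $\eta^2$ (Lemma~\ref{upper}). In this section the constants $c,C$ depend only on $n$.

\subsection{Stopping scales}
Put $c_j=P_0/P_j(x_j,t_j)$, so that $c_j\to0$. We replace $\sigma_j$ by $c_j\overline{g_j(x_j)}\,\sigma_j^{x_j,t_j}$, keep the notation $\sigma_j,\mu_j,g_j,P_j$, and set
\[
F_j\coloneqq t_j^{-1}(F_j^{i_j-1}-x_j)\cap\overline{B(0,4)}.
\]
The symbols $x_j,t_j$ are now free for other uses. For $x\in F_j$, the function $P_j(x,\cdot)$ is unbounded and \eqref{A} holds with $c_j$ in place of $C_j$. By \eqref{A} and \eqref{B},
\begin{equation}\label{start}
\mu_j\to\lambda,\qquad|\sigma_j-\mu_j|(B(0,4))\to0,\qquad\beta_j\coloneqq\mu_j(B(0,4)\setminus F_j)\to0.
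\end{equation}
Every sequence $(x_j,t_j)$ with $x_j\in F_j$ and $\inf_jP_j(x_j,t_j)>0$ corresponds to an admissible sequence for the original measures. So Lemmas~\ref{blow} and~\ref{persist} remain available. In particular, since $Z(\lambda)=\R^m$, Lemma~\ref{blow}\ref{inZ} gives $\max_{x\in F_j}|x^\perp|\to0$. Hence $\mu_j^{x,t}\to\lambda$ uniformly for $x\in F_j$ and $t$ in compact subsets of $(0,\infty)$.

For $\theta>0$ and a linear map $A\colon\R^m\to\R^{n-m}$, let $\lambda_{\theta,A}$ be the image of $\theta\lambda$ under $p\mapsto(p,Ap)$. Put $\Delta(\lambda_{\theta,A})=\min\{1,|\theta-1|+|A|\}$, and $\Delta=1$ on the other $m$-flat measures. This is a continuous function on a closed subset of $\MM$, and we extend it continuously to $\MM$. Let $\eta\in(0,\frac1{10})$ be so small that $\frac12P_0<P\lambda_{\theta,A}(0,1)<2P_0$ whenever $|\theta-1|+|A|\le\eta$. For $x\in F_j$ define
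\[
d(x)\coloneqq\sup\big\{t\in(0,10];\ \Delta(\mu_j^{x,t})>\eta\ \text{ or }\ P_j(x,t)\notin[\tfrac12P_0,2P_0]\big\}.
\]
Here and below we often suppress the dependence on $j$, and we take $j$ large. Since $P_j(x,\cdot)$ is unbounded, $d(x)>0$. The function $d$ is lower semicontinuous, so $\min_{F_j}d>0$. The uniform convergence above gives $\sup_{F_j}d\to0$.

\begin{lemma}\label{stop}
If $x_j\in F_j$ and $t_j\in[d(x_j),10]$, then a subsequence of $\mu_j^{x_j,t_j}$ converges to some $\lambda_{\theta,A}$ with $|\theta-1|+|A|\le\eta$. Equality holds if $t_j=d(x_j)$ for all $j$. Moreover, for large $j$,
\begin{equation}\label{cone}
|x-x'|\le\max\{d(x),2|\pi x-\pi x'|\}\quad\text{for all }x,x'\in F_j.
\end{equation}
\end{lemma}

\begin{proof}
For $t\in[d(x_j),10]$ we have $\Delta(\mu_j^{x_j,t})\le\eta$ and $P_j(x_j,t)\in[\frac12P_0,2P_0]$. The first claim follows from Lemma~\ref{persist} applied to $(x_j,10)$. At $t=d(x_j)$, either $\Delta=\eta$ or $P_j\in\{\frac12P_0,2P_0\}$. By the choice of $\eta$, the second alternative cannot occur infinitely often along the subsequence. This gives the equality.

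If \eqref{cone} fails for pairs $x_j,x_j'$, apply the first claim with $t_j=|x_j-x_j'|\le8$. By Lemmas~\ref{blow}\ref{inZ} and~\ref{basic}\ref{flat}, a subsequence of $(x_j'-x_j)/t_j$ tends to a unit vector $z$ on the graph of $A$. But $|\pi z|\le\frac12$, which is impossible since $|A|\le\eta$.
\end{proof}

\subsection{The approximating graph}
For $p\in\R^m$ let
\[
D(p)\coloneqq\min_{x\in F_j}\big(|p-\pi x|+d(x)\big),
\]
and let $x(p)$ be a minimizer. The function $D$ is $1$-Lipschitz and bounded away from zero for each $j$. By \eqref{start}, $\sup_{B_4}D\to0$. Define
\[
W\coloneqq\Big\{y\in\R^n;\ \min_{x\in F_j}\big(|y-x|+d(x)\big)\le3D(\pi y)\Big\}.
\]
This set has three properties.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $F_j\subset W$. This follows from \eqref{cone} with $x'=y\in F_j$ and $x=x(\pi y)$.
\item\label{W2} If $x\in F_j$, $r\ge d(x)$, $y\in W$ and $|\pi y-\pi x|\le2r$, then $|y-x|<40r$. Indeed, $D(\pi y)\le3r$, so $|y-x'|\le9r$ for some $x'\in F_j$, and then $|x-x'|\le22r$ by \eqref{cone}.
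\item\label{W3} If $|\pi y-p|\le D(p)/10$ and $|y^\perp-x(p)^\perp|\le D(p)$, then $y\in W$. Indeed, $|y-x(p)|+d(x(p))\le2.1D(p)\le3D(\pi y)$.
\end{enumerate}
Fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ with integral $1$. For small $\kappa>0$ put $\ell=\kappa D$, $t(p)=\sqrt\kappa\,D(p)$, and
\[
\Phi(q,y)\coloneqq\ell(\pi y)^{-m}\varphi\Big(\frac{q-\pi y}{\ell(\pi y)}\Big).
\]
Then $\int\Phi(q,y)\,dq=1$, and $\Phi(q,y)\ne0$ implies $|q-\pi y|\le2\kappa D(q)$. For $q\in B_3$ define
\[
\rho(q)\coloneqq\int_W\Phi(q,y)\,d\mu_j(y),\qquad h(q)\coloneqq\frac1{\rho(q)}\int_Wy^\perp\Phi(q,y)\,d\mu_j(y),\qquad\Gamma(q)\coloneqq(q,h(q)).
\]
The next lemma shows in particular that $\rho>0$, so these functions are smooth.

\begin{lemma}\label{graph}
If $\kappa$ is small and $j\ge j(\kappa)$, then for all $p\in B_3$ we have
\begin{gather}
|\rho(p)-1|+|\nabla h(p)|\le\eta+C\kappa,\qquad|h(p)-x(p)^\perp|\le D(p),\label{g1}\\
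|\nabla\rho(p)|+|\nabla^2h(p)|\le C/D(p),\label{g2}\\
\int_W|y-\Gamma(p)|\,\Phi(p,y)\,d\mu_j(y)\le C\kappa D(p),\label{g3}\\
|R\sigma_j(\Gamma(p),t(p))|\le C\kappa.\label{g4}
\end{gather}
\end{lemma}

\begin{proof}
Fix $\kappa$. It suffices to prove the estimates along a subsequence of any given sequence $p_j\in B_3$. Write $x_j=x(p_j)$, $D_j=D(p_j)$ and $\ell_j=\kappa D_j$. By Lemma~\ref{stop} we may assume that $\mu_j^{x_j,D_j}\to\lambda_{\theta,A}$, with $|\theta-1|+|A|\le\eta$. Put $z_j=(p_j,x_j^\perp+A(p_j-\pi x_j))$. The points $(z_j-x_j)/D_j$ are bounded and lie on the graph of $A$, so also $\mu_j^{z_j,\ell_j}\to\lambda_{\theta,A}$.

The functions $v\mapsto\ell(p_j+\ell_jv)/\ell_j$ are $\kappa$-Lipschitz and equal $1$ at the origin. We may assume that they converge locally uniformly to a function $b$. By \ref{W2} and \ref{W3}, the part of $(W-z_j)/\ell_j$ above $\overline{B_3}$ is bounded uniformly in $j$, and it contains a fixed neighborhood of the graph of $A$ there. So the restriction to $W$ has no effect in the limit. In $C^2(B_1)$, as functions of $q$, we get
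\[
\rho(p_j+\ell_jq)\to\theta I_0(q),\qquad\frac{h(p_j+\ell_jq)-z_j^\perp}{\ell_j}\to\frac{AI_1(q)}{I_0(q)},
\]
where
\[
I_0(q)=\int b(v)^{-m}\varphi\Big(\frac{q-v}{b(v)}\Big)dv,\qquad I_1(q)=\int v\,b(v)^{-m}\varphi\Big(\frac{q-v}{b(v)}\Big)dv.
\]
Only $|v|\le3$ contributes, and there $|b-1|\le3\kappa$. Hence $I_0-1$ and $I_1(q)-q$ are $O(\kappa)$ in $C^2(B_1)$. Evaluating at $q=0$, we obtain $|\Gamma(p_j)-z_j|\le C\kappa\ell_j$, together with \eqref{g1} and \eqref{g2}. The same passage to the limit bounds the integral in \eqref{g3} by $C\ell_j$.

Finally, we may assume that $(\Gamma(p_j)-x_j)/D_j$ converges to a point $z$. This point is within $C\kappa^2$ of the graph of $A$. By \eqref{A} we have $R\sigma_j(x_j,D_j)\to0$. So \eqref{diff} and Lemma~\ref{basic}\ref{flat} give
\[
|R\sigma_j(\Gamma(p_j),t(p_j))|\to|\widetilde R\lambda_{\theta,A}(z,\sqrt\kappa)|\le C\kappa^{3/2},
\]
which proves \eqref{g4}.
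\end{proof}

From now on we take $\kappa=\kappa_j\to0$ so slowly that Lemma~\ref{graph} applies for all large $j$. By \eqref{g1}, $h\to0$ uniformly on $B_3$. Let $\omega_j$ be the image of $\rho\,\lambda|_{B_3}$ under $\Gamma$.

\subsection{Two incompatible estimates}
The balls of radius $d(x)$ now play the role of the gaps in \cite{GK}. Each of them carries a definite defect, and a disjoint family of them accounts for a fixed proportion of the mass.

\begin{lemma}\label{lower}
For large $j$ we have $\int_{B_{3/2}}(|\rho-1|+|\nabla h|)\ge c\eta$.
\end{lemma}

\begin{proof}
By Vitali's covering lemma, there are points $x_i\in F_j\cap B(0,1)$, with $r_i=d(x_i)$, such that the balls $B(x_i,40r_i)$ are disjoint and the balls $B(x_i,200r_i)$ cover $F_j\cap B(0,1)$. Since $P_j(x_i,r_i)\le2P_0$, we have $\mu_j(B(x_i,200r_i))\le Cr_i^m$. So \eqref{start} gives $\sum_ir_i^m\ge c$.

Discard the indices with $\mu_j(B(x_i,40r_i)\setminus F_j)>\sqrt{\beta_j}\,r_i^m$. They contribute at most $\sqrt{\beta_j}$ to this sum. The discs $\pi x_i+B_{r_i}$ lie in $B_{3/2}$ and are disjoint by \eqref{cone}. It is therefore enough to show that, for large $j$, the average of $|\rho-1|+|\nabla h|$ on each remaining disc is at least $\eta/2$.

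Choose one remaining pair $(x,r)$ for each $j$ in an infinite set. By Lemma~\ref{stop} we may assume that $\mu_j^{x,r}\to\lambda_{\theta,A}$ with $|\theta-1|+|A|=\eta$. Let $f\in C_c^1(B_1\times\R^{n-m})$. Then
\[
\int f\,d\omega_j^{x,r}-\int f\,d(\mu_j|_W)^{x,r}
=\frac1{r^m}\int_{\pi x+B_{2r}}\int_W\Big(f\Big(\frac{\Gamma(q)-x}r\Big)-f\Big(\frac{y-x}r\Big)\Big)\Phi(q,y)\,d\mu_j(y)\,dq.
\]
Here $D(q)\le3r$, so this tends to $0$ by \eqref{g3}. By \ref{W1}, \ref{W2} and our choice of the pairs,
\[
\int f\,d(\mu_j|_W)^{x,r}=\int_{B(0,40)}f\,d\mu_j^{x,r}+O\big(\sqrt{\beta_j}\big)\to\int f\,d\lambda_{\theta,A}.
\]
Thus $\omega_j^{x,r}$ converges vaguely to $\lambda_{\theta,A}$ above $B_1$. These measures have densities $\rho(\pi x+rq)\in[\frac12,2]$ on the graphs of the $1$-Lipschitz functions $(h(\pi x+rq)-x^\perp)/r$. By the Arzel\`a--Ascoli theorem, these functions converge uniformly on $B_1$ to $Aq$, and the densities converge weakly to $\theta$. So the averages of $\rho-1$ and $\nabla h$ on $\pi x+B_r$ tend to $\theta-1$ and $A$. This proves the claim.
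\end{proof}

Call a sequence of functions on $B_2$ \emph{negligible} if it is the sum of a sequence with bounded Lipschitz constants and a sequence that tends to $0$ in measure. Fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{5/2}$, and put
\[
h_j\coloneqq\chi h,\qquad u_j\coloneqq(\rho-1)\mathbf 1_{B_3}.
\]
For large $j$, both $|\nabla h_j|$ and $|u_j|$ are at most $2\eta$. Both $\nabla h_j$ and $u_j$ tend weakly to $0$. For $\nabla h_j$ this holds because $h\to0$ uniformly. For $u_j$ it follows from the definition of $\rho$, \eqref{start}, \ref{W1} and \ref{W2}, since $\sup_{B_4}D\to0$.

\begin{lemma}\label{negl}
The sequence $T_j(p)\coloneqq\pv\int_{B_3}K(\Gamma(p)-\Gamma(q),0)\,\rho(q)\,dq$ is negligible.
\end{lemma}

\begin{proof}
Let $d\mu_j'(y)=\big(\int_{B_3}\Phi(q,y)\,dq\big)\,d\mu_j|_W(y)$, so that $\mu_j'\le\mu_j$. With every transform $R$ evaluated at $(\Gamma(p),t(p))$, we have
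\[
T_j=(T_j-R\omega_j)+(R\omega_j-R\mu_j')+R(\mu_j'-\sigma_j)+R\sigma_j.
\]
The last term tends to $0$ uniformly by \eqref{g4}. We treat the other three in order.

The kernel $G=K(\cdot,0)-K(\cdot,t(p))$ is odd, and
\[
|G(z)|+|z||\nabla G(z)|\le C|z|^{-m}\min\{1,t(p)^2|z|^{-2}\}.
\]
So the region $|q-p|\ge D(p)/2$ contributes $O(\kappa)$ to $T_j-R\omega_j$. On the region $|q-p|<D(p)/2$ we subtract $G(\nabla\Gamma(p)(p-q))\rho(p)$, whose principal value integral is zero. By \eqref{g2}, what remains is at most
\[
C\int_0^\infty\frac r{D(p)}\min\Big\{1,\frac{t(p)^2}{r^2}\Big\}\frac{dr}r\le C\sqrt\kappa.
\]

Next,
\[
R\omega_j-R\mu_j'=\int_{B_3}\int_W\big(K(\Gamma(p)-\Gamma(q),t(p))-K(\Gamma(p)-y,t(p))\big)\Phi(q,y)\,d\mu_j(y)\,dq.
\]
If $\Phi(q,y)\ne0$ and $v$ lies on the segment from $q$ to $\pi y$, then $|v-q|\le2\sqrt\kappa\,t(q)$. Since $t(\cdot)$ is $\sqrt\kappa$-Lipschitz, it follows that $|p-v|+t(p)\ge\frac12(|p-q|+t(q))$. The difference of the kernels is thus at most $C|y-\Gamma(q)|(|p-q|+t(q))^{-m-1}$. Using \eqref{g3} and integrating in $p$, we get
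\[
\|R\omega_j-R\mu_j'\|_{L^1(B_2)}\le C\int_{B_3}\frac{\kappa D(q)}{t(q)}\,dq\le C\sqrt\kappa.
\]

Finally, $\mu_j'=\mu_j|_W$ on $B(0,\frac52)$ for large $j$. So $|\mu_j'-\sigma_j|(B(0,\frac52))\to0$ by \eqref{start} and \ref{W1}. The transform of this part of $\mu_j'-\sigma_j$ tends to $0$ in measure, by \eqref{avg} and Lemma~\ref{CZ}\ref{weak} with $f=h_j$. The transform of the part outside $B(0,\frac52)$ has gradient at most $CP_j(0,1)\le C$ on $B(0,\frac94)\times(0,\infty)$. Its composition with $p\mapsto(\Gamma(p),t(p))$ therefore has a bounded Lipschitz constant on $B_2$.
\end{proof}

\begin{lemma}\label{upper}
We have $\limsup_j\big(\|\rho-1\|_{L^2(B_{3/2})}+\|\nabla h\|_{L^2(B_{3/2})}\big)\le C\eta^2$.
\end{lemma}

\begin{proof}
Let $\RR=(\RR_1,\dots,\RR_m)$ be the singular integral on $\R^m$ with kernel $v/|v|^{m+1}$. Put
\[
L_j\coloneqq\Big(\RR u_j,\ \sum_{i=1}^m\RR_i\partial_ih_j\Big).
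\]
Integration by parts shows that the second component equals $\pv\int(h_j(p)-h_j(q))|p-q|^{-m-1}dq$. The sequence $L_j$ is bounded in $L^2$ and in $L^4$, and tends weakly to $0$.

We claim that $L_j$ is the linear part of $T_j$. Replacing $h$ by $h_j$ changes $T_j$ by $o(1)$, uniformly on $B_2$. For $(v,\zeta)\in\R^m\times\R^{n-m}$ write
\[
K((v,\zeta),0)=\frac{(v,\zeta)}{|v|^{m+1}}+Q(v,\zeta),
\]
and multiply the first summand by $\rho=1+u_j$. The function $\RR\mathbf 1_{B_3}$ is smooth on $\overline{B_2}$, and $h_j(p)\int_{\R^m\setminus B_3}|p-q|^{-m-1}dq$ tends to $0$ uniformly there. So, up to a negligible sequence, $T_j=L_j+E_j$, where
\[
E_j(p)=\Big(0,\ \pv\int\frac{h_j(p)-h_j(q)}{|p-q|^{m+1}}\,u_j(q)\,dq\Big)+\pv\int_{B_3}Q(p-q,h_j(p)-h_j(q))\,\rho(q)\,dq.
\]
Consider the kernels $\zeta/|v|^{m+1}$ and $\eta^{-2}Q(v,\eta\zeta)$. Multiply them by a smooth even cutoff, homogeneous of degree $0$, which equals $1$ for $|\zeta|\le2|v|$ and $0$ for $|\zeta|\ge3|v|$. The resulting kernels satisfy the assumptions of Lemma~\ref{CZ}\ref{L2}, uniformly in $\eta$. That lemma, with $f=h_j/\eta$, gives
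\[
\|E_j\|_2\le C\eta\|u_j\|_2+C\eta^2\|\rho\|_{L^2(B_3)}\le C\eta^2.
\]

By Lemma~\ref{negl}, the sequence $N_j=L_j+E_j$ is negligible. It is also bounded in $L^2(B_2)$. Hence its Lipschitz parts are uniformly bounded, and so they are precompact in $C(\overline{B_2})$. Its other parts are then bounded in $L^2$ and tend to $0$ in measure, so they tend to $0$ in $L^{4/3}$. Fix $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{3/2}$. It follows that $\int\psi^2L_j\cdot N_j\to0$. Therefore $\|\psi L_j\|_2^2\le\|\psi L_j\|_2\|E_j\|_2+o(1)$, and
\[
\limsup_j\|\psi L_j\|_2\le C\eta^2.
\]
The commutators $[\psi,\RR_i]$ are compact on $L^2(\R^m)$, and $h_j\nabla\psi\to0$ uniformly. By the weak convergence of $u_j$ and $\nabla h_j$, and by Plancherel's theorem,
\[
\|\psi L_j\|_2^2=\|\RR(\psi u_j)\|_2^2+\Big\|\sum_i\RR_i\partial_i(\psi h_j)\Big\|_2^2+o(1)\ge c\big(\|\psi u_j\|_2^2+\|\nabla(\psi h_j)\|_2^2\big)+o(1).
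\]
This proves the lemma.
\end{proof}

Lemmas~\ref{lower} and~\ref{upper} and the Cauchy--Schwarz inequality give $c\eta\le C\eta^2$, which is false for small $\eta$. This proves Proposition~\ref{reduction}, and with it Theorem~\ref{main}.

\section{Proof of Theorem~\ref{rect}}\label{S6}

By \eqref{avg}, condition \eqref{hyp} holds with $\sigma=\mu$ for every $\varepsilon>0$ on the set in the theorem. So \eqref{limit} holds almost everywhere on that set, and the part with $k=0$ is discrete. Fix an integer $k\in[1,s)$ and $N\in\N$. Let $F$ be the set of points at which $R_*\mu\le N$ and \eqref{limit} holds with this $k$. It suffices to show that $\mu|_F$ is $k$-rectifiable.

Let $x\in F$ be a $\mu$-density point of $F$. Below, $t$ is small and the constants may depend on $x$. Put $\alpha=(s-k)/3$ and $H(t)=H_\mu(x,t)$. Since $a(\mu_{x,t})\to k-s$, we have $P\mu(x,t)\ge t^{-2\alpha}$. By \eqref{avg} and Lemma~\ref{basic}\ref{taylor},
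\begin{equation}\label{rate}
|H(\tau)(x'-x)|\le Ct^{1+2\alpha}\quad\text{for }x'\in F\cap B(x,2t^{1+\alpha})\text{ and }\tau\in[t,2t].
\end{equation}
By \eqref{limit} and the choice of $x$, there are $x_1,\dots,x_k\in F$ for which the vectors $(x_i-x)/t^{1+\alpha}$ are within $o(1)$ of an orthonormal system. Let $V_t$ be their span. Then \eqref{rate} gives
\begin{equation}\label{small}
\|H(\tau)|_{V_t}\|\le Ct^\alpha\quad\text{for }\tau\in[t,2t].
\end{equation}
By Lemma~\ref{basic}\ref{trace},
\[
t\,\partial_t\log\big(t^{s-k}P\mu(x,t)\big)\ge-Ct^\alpha.
\]
So $t^{s-k}P\mu(x,t)$ stays bounded as $t\to0$, and $\mu(B(x,t))\le Ct^k$. Since this holds at almost every point of $F$, the measure $\mu|_F$ is absolutely continuous with respect to $\HH^k$, see \cite[Theorem~6.9]{Ma}.

By \eqref{limit} and Lemma~\ref{basic}\ref{flat}, the symmetric matrix $H(t)$ has $k$ eigenvalues tending to $0$ and $n-k$ eigenvalues tending to $1$. Let $U_t$ be the span of the eigenvectors of the first group. Then $\dist(v,U_t)\le2|H(t)v|$ for all $v$. By \eqref{small}, the planes $U_\tau$ with $\tau\in[t,2t]$ are all within $Ct^\alpha$ of $V_t$. Summing over dyadic scales, we see that $U_t$ converges to a $k$-plane $U$. Applying \eqref{rate} with $t^{1+\alpha}=|x'-x|$, we obtain
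\[
\dist(x'-x,U)=o(|x'-x|)\quad\text{as }F\ni x'\to x.
\]
The set of points of $F$ at which $F$ has such a tangent plane is covered by countably many Lipschitz images of $\R^k$, by the cone criterion \cite[Lemma~15.13]{Ma}. This completes the proof.

\medskip
We end with the application to principal values. It requires no assumption on the density of the measure.

\begin{corollary}
Let $\mu$ be a finite positive Borel measure on $\R^n$, let $s\in(0,n]$, and suppose that the finite limit $\lim_{r\to0}R_r\mu(x)$ exists for all $x$ in a Borel set $E$. Then
\[
\mu|_E=\mu_*+\sum_{0\le k\le s}\mu_k,
\]
where $\mu_k$ is $k$-rectifiable and $\Theta^*(\mu,\cdot)=0$ holds $\mu_*$-almost everywhere.
\end{corollary}

\begin{proof}
On $E$ we have $R_*\mu<\infty$, so Theorem~\ref{rect} applies to the points of infinite density. Let $E'$ be the set of points of $E$ with $0<\Theta^*(\mu,\cdot)<\infty$. If $s$ is not an integer, then $\mu(E')=0$ by \cite[Theorem~1]{RT}. If $s$ is an integer, then $E'$ is an $s$-rectifiable set by \cite[Theorem~1.2]{To08}, and $\mu|_{E'}$ is absolutely continuous with respect to $\HH^s$ because the density is finite.
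\end{proof}

\end{document}
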